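\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\LV}{\mathcal{L}_V}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\trf}{\operatorname{tr}^{\flat}}
\newcommand{\st}{{*}}

\begin{document}

\title{Ruelle resonances without hyperbolicity:\\
a Weyl law for Reeb flows in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every smooth Reeb flow on a closed three-manifold, acting on
one-forms, has a discrete spectrum of Ruelle resonances in the upper half
plane. No hyperbolicity is assumed. Together with certain real eigenvalues,
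these resonances obey a Weyl law. For nondegenerate flows the non-real ones
are the zeros of a dynamical zeta function. It follows that the Ruelle zeta
function of a nonpositively curved surface of genus at least two continues
to $\Re s>0$. Under an explicit curvature condition, which allows flat
cylinders, the prime geodesic theorem then holds with an exponentially small
relative error.
\end{abstract}

\tableofcontents

\section{Introduction}

A flow moves points, but it also transports functions and differential forms,
and this second action is linear. When the flow is chaotic the linear action
is the easier one to describe. Its long time behavior is governed by a
discrete set of complex frequencies, the Ruelle resonances, which are also
the singularities of zeta functions built from the periodic orbits.

For Anosov flows, the resonances were realized as eigenvalues in anisotropic
spaces by O.~Butterley and C.~Liverani \cite{BL} and by F.~Faure and
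J.~Sj\"ostrand \cite{FS}. The second paper also gave the first upper bound for
their density at high frequency. This was followed by the continuation of the
zeta functions \cite{GLP,DZ}, the sharp upper bound for contact flows
\cite{DDZ} and a fractal upper bound for general flows \cite{FT1}. Lower
bounds are harder. For general Anosov flows, sublinear ones were obtained in
\cite{JZ,JT}. For contact Anosov flows, F.~Faure and M.~Tsujii \cite{FT2,FT3}
showed that the resonances form bands, and proved a Weyl law for a band which
is isolated from the others. In their work a quantum dynamics appears inside
the classical one.

In all these papers the function space is built from the stable and unstable
directions. They do not apply to a flow which has one elliptic or parabolic
closed orbit. We show here that, for contact flows in dimension three,
hyperbolicity is not needed, either for the discreteness of the spectrum or
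for the Weyl law.

\paragraph{A conservation law in place of an escape function:}
Every flow on a three-manifold preserves the helicity $\int u\wedge d\bar u$
of one-forms. This Hermitian form is indefinite, and usually gives no control
on growth. But when it is restricted in a natural way by a contact structure,
one of its two signs becomes very rare: essentially only finitely many
directions of that sign have a given frequency along the flow. They
correspond to the lowest Landau level. The transfer operator is therefore
unitary for a form which is almost definite. Such an operator can only have a
discrete set of growing modes, and the number of directions of the rare sign
dictates the number of resonances.

In Sections \ref{sec:reeb} and \ref{sec:hel} we construct this form. Section
\ref{sec:spec} contains the results. Theorem \ref{th:disc} gives the discrete
spectrum. The main result is the Weyl law, Theorem \ref{th:weyl}. Theorem
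\ref{th:gap} locates the resonances at high frequency, Theorem \ref{th:zeta}
relates them to periodic orbits, and Corollary \ref{cor:npc} is the
application to nonpositive curvature.

The method is restricted to dimension three, and it says nothing about the
lower half plane, where the resonances of an Anosov flow acting on functions
lie. The upper half plane is the one which matters for counting periodic
orbits. For a hyperbolic surface it contains the whole critical strip of the
Selberg zeta function.

Several ideas come from elsewhere. The operator $D$ below is due to M.~Rumin
\cite{Ru}. The invariant subspace argument is that of L.~Pontryagin and
M.~Krein \cite{Kr}. The role of the lowest Landau level is suggested by
\cite{FT2,FT3}. The closest precedent that we know for continuing a signed
zeta function without hyperbolicity is the kneading theory of J.~Milnor and
W.~Thurston \cite{MT}, and its extension to higher dimensional maps by
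M.~Baillif \cite{Ba}.

\section{Reeb flows}\label{sec:reeb}

Let $X$ be a closed connected smooth manifold of dimension three. The letter
$c$ denotes constants which may change from line to line.

\begin{defn}
A \textbf{contact form} is a smooth one-form $\alpha$ such that
$dx:=\alpha\wedge d\alpha$ vanishes nowhere. Its \textbf{Reeb vector field}
$V$ is defined by $\alpha(V)=1$ and $\iota_Vd\alpha=0$. The flow $\phi_t$ of
$V$ preserves $\alpha$, $dx$ and the plane field $\xi:=\ker\alpha$. We orient
$X$ by $dx$ and put
\[
\Vol:=\int_Xdx,\qquad \rho_t:=\sup_X\|d\phi_t|_\xi\|,\qquad
\chi:=\lim_{t\to+\infty}\tfrac1t\log\rho_t .
\]
\end{defn}

\paragraph{Remarks:}
\begin{itemize}
\item The geodesic flow of any Riemannian surface is a Reeb flow, with
$\Vol=2\pi\,\mathrm{Area}$.
\item A Reeb flow may be periodic, integrable, Anosov, or have elliptic
islands surrounded by chaotic regions. We make no assumption of this kind.
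\end{itemize}

\subsection{Horizontal forms}

Let $\Omega\simeq C^\infty(X;\xi^*\otimes\mathbb C)$ be the space of smooth
complex one-forms $u$ with $u(V)=0$. Define $d_0:C^\infty\to\Omega$ and
$d_1:\Omega\to C^\infty$ by
\begin{equation}\label{eq:d}
df=d_0f+(Vf)\alpha,\qquad du=\alpha\wedge\LV u+(d_1u)\,d\alpha .
\end{equation}
Both operators commute with the flow, and $d^2=0$ gives
\begin{equation}\label{eq:dd}
d_1d_0=-V .
\end{equation}
Fix a smooth metric on $\xi$ with area form $d\alpha$. Let $(\cdot|\cdot)$ and
$\|\cdot\|$ refer to $L^2(dx)$. The Hodge star of $\xi^*$ satisfies
$\st^2=-1$ and $\int\alpha\wedge u\wedge\bar v=(\st u|v)$. Stokes' formula
applied to $f\alpha\wedge\bar v$ gives
\begin{equation}\label{eq:adj}
d_1^*=-\st d_0,\qquad d_1=d_0^*\st,\qquad \Delta:=d_0^*d_0=d_1d_1^* .
\end{equation}
We also use the self-adjoint involution $\sigma:=i\st$, and the smooth bundle
map
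\[
A:=\LV\st-\st\LV .
\]
It anticommutes with $\st$, so its trace is zero.

For $k\ge0$, the \textbf{Folland--Stein space} $S^k$ consists of the functions
or forms whose derivatives of order at most $k$ along $\xi$ are in $L^2$. Its
dual is $S^{-k}$. The flow preserves these spaces, and the inclusion
$S^1\subset L^2$ is compact. If $e_1,e_2$ is a local oriented orthonormal
frame of $\xi$, then $[e_1,e_2]=-V$ modulo $\xi$, so $V$ counts as two
derivatives.

\section{Transfer operator and helicity}\label{sec:hel}

\subsection{The transfer operator}

\begin{defn}
The \textbf{transfer operator} on $\Omega$ is $M_t:=\phi_{-t}^*=e^{-itH}$,
with generator $H:=-i\LV$. The same operators acting on functions are written
$M^0_t$ and $H_0$.
\end{defn}

The operator $H_0$ is self-adjoint on $L^2$, so $R_0(\lambda):=(H_0-\lambda)^{-1}$
is holomorphic for $\Im\lambda>0$. On the contrary, $M_t$ can grow like
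$e^{\chi t}$ on $L^2$.

\subsection{An invariant Hermitian form}

\begin{lem}\label{lem:form}
Let $D:=\LV+d_0d_1$ and $C:=-\st D=d_1^*d_1-\st\LV$. Then $D$ commutes with
$M_t$, $Dd_0=0$, and $\ker D/d_0C^\infty\simeq H^1(X;\mathbb C)$. The form
\begin{equation}\label{eq:hel}
[u,v]:=(Cu|v)=(d_1u|d_1v)-\int\alpha\wedge\LV u\wedge\bar v
\end{equation}
is Hermitian, independent of the metric and invariant under $M_t$.
\end{lem}

\begin{proof}
$Dd_0=0$ follows from \eqref{eq:dd}. By \eqref{eq:d}, the form
$\tilde u:=u-(d_1u)\alpha$ satisfies $d\tilde u=\alpha\wedge Du$. Every closed
one-form is of this type, and $\widetilde{d_0f}=df$. This identifies the
cohomology. Finally $[u,v]=-\int d\tilde u\wedge\overline{\tilde v}$, which
has the stated properties.
\end{proof}

\subsection{A family of sub-Laplacians}

For $a\in\mathbb R$ consider the symmetric operator
\[
L_a:=d_0d_0^*+d_1^*d_1-(a-1)\st\LV .
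\]
In a local frame, $d_0^*u=-e_1u_1-e_2u_2$ and $d_1u=e_1u_2-e_2u_1$ up to terms
of order zero. Hence
\begin{equation}\label{eq:La}
L_a=-(e_1^2+e_2^2)-a\st V+(\text{at most one derivative along }\xi).
\end{equation}
The operator $L_1$ is nonnegative, and commutes with $\st$ by \eqref{eq:adj}.
We are mainly interested in
\begin{equation}\label{eq:L}
L:=L_2=C+d_0d_0^*,\qquad\text{for which}\qquad \st L-L\st=\st A .
\end{equation}
By Proposition \ref{pr:hypo}, $L$ is self-adjoint with discrete spectrum, and
$\operatorname{Dom}|L|^{k/2}=S^k$.

Since $Cd_0=0$ and $d_0^*C=0$, the two terms of $L$ have product zero in both
orders. So there is an orthonormal basis of smooth joint eigenvectors of $C$
and $d_0d_0^*$. Sorting them by the sign of the eigenvalue of $C$, we get
\[
L^2=\E_-\oplus\E_0\oplus\E_+ ,
\]
with orthogonal projectors $\Pi_-,\Pi_0,\Pi_+$, and we put $\Pi:=\Pi_-+\Pi_+$.
These projectors act on every $S^k$. On $\E_\pm$ we have $d_0^*=0$ and $L=C$.
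On $\E_0$ we have $L=d_0d_0^*\ge0$. Thus $\Pi_-$ is the negative spectral
projector of $L$. With $\Delta^{-1}$ set to zero on the constants,
\begin{equation}\label{eq:Pi0}
\Pi_0=d_0\Delta^{-1}d_0^*+(\text{the projector onto }\ker L\simeq H^1(X;\mathbb C)).
\end{equation}

\begin{lem}\label{lem:basic}
The operator $|L|^{1/2}(1-\Pi_-)\sigma\Pi_-|L|^{1/2}$ is bounded on $L^2$.
Moreover $\|d_1u\|\le c\|u\|$ for $u\in\E_-\cap S^1$.
\end{lem}

\begin{proof}
Let $Y:=(1-\Pi_-)\sigma\Pi_-$. Then $Z:=|L|Y+Y|L|=LY-YL$ is bounded, by
\eqref{eq:L}. If $u,v$ are finite sums of eigenvectors,
\[
\big(|L|^{1/2}Y|L|^{1/2}u\big|v\big)
=\int_0^\infty\big(Z|L|^{1/2}e^{-t|L|}u\,\big|\,|L|^{1/2}e^{-t|L|}v\big)\,dt .
\]
By Cauchy--Schwarz this is at most $\frac12\|Z\|\|u\|\|v\|$ in modulus. For
$u\in\E_-\cap S^1$ we deduce
\[
\|d_1u\|=\|d_0^*\Pi_0\sigma u\|=\big\||L|^{1/2}\Pi_0\sigma u\big\|
\le c\big\||L|^{-1/2}u\big\|\le c\|u\|.\qedhere
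\]
\end{proof}

\section{Spectrum of resonances}\label{sec:spec}

\subsection{The Sobolev space}

The form $[\cdot,\cdot]$ is continuous on $S^1$, and its radical is
$S^1\cap\E_0$. We work in the quotient by the radical, which we identify with
\[
\V:=\Pi S^1=\V_-\oplus\V_+,\qquad \V_\pm:=\Pi_\pm S^1,\qquad
\|u\|_\V:=\big\||C|^{1/2}u\big\| .
\]
This norm is equivalent to that of $S^1$, and
$[u,u]=\|\Pi_+u\|_\V^2-\|\Pi_-u\|_\V^2$. The quotient and its form do not
depend on the metric.

The group $M_t$ induces on $\V$ a strongly continuous group
$U_t=\Pi M_t=e^{-itP}$ which preserves $[\cdot,\cdot]$. The smooth elements
of $\V$ are dense and invariant, so they are a core for $P$. On them, since
$\Pi d_0=0$,
\begin{equation}\label{eq:P}
P=\Pi H=-i\Pi D=-\Pi\sigma C .
\end{equation}
We write $R(\lambda):=(P-\lambda)^{-1}$.

\subsection{Main results on the spectrum of Ruelle resonances}

\begin{thm}\label{th:disc}
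\textbf{``Discrete spectrum''.} For every Reeb flow on $X$, the non-real
spectrum of $P$ consists of isolated eigenvalues of finite algebraic
multiplicity, with bounded imaginary parts. The resolvent
$(H-\lambda)^{-1}:\Omega\to\mathcal D'$ has a meromorphic extension from
$\Im\lambda\gg1$ to $\Im\lambda>0$. Its poles are the eigenvalues of $P$ in
this half plane, and the rank of each residue is the algebraic multiplicity.
\end{thm}

Let $\mathcal R_\lambda:=\bigcup_k\ker(P-\lambda)^k$. If $\lambda$ is not
real, the invariance of $[\cdot,\cdot]$ forces it to vanish on
$\mathcal R_\lambda$. This suggests which real eigenvalues should be counted
together with the poles.

\begin{defn}
For $\Im\lambda\ge0$, let $m(\lambda)$ be the largest dimension of a subspace
of $\mathcal R_\lambda$ on which $[u,u]\le0$. We call $\lambda$ a
\textbf{Ruelle resonance}, of multiplicity $m(\lambda)$, if $m(\lambda)>0$.
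For $\Im\lambda>0$ this is the algebraic multiplicity.
\end{defn}

\begin{thm}\label{th:weyl}
\textbf{``Weyl law''.} For every Reeb flow on $X$, the resonances form a
discrete subset of $\mathbb C$ and have finite multiplicities. As
$E\to+\infty$,
\begin{equation}\label{eq:weyl}
\sum_{0<\Re\lambda\le E}m(\lambda)=\frac{\Vol}{8\pi^2}E^2+o(E^2),
\qquad\sum_{|\Re\lambda-E|\le1}m(\lambda)=O(E).
\end{equation}
\end{thm}

\begin{cor}\label{cor:anosov}
\textbf{``Anosov flows''.} If the flow is Anosov, there is no real resonance.
Hence, without any pinching condition, \eqref{eq:weyl} holds for its usual
Ruelle resonances on $\Omega$ in the open upper half plane.
\end{cor}

\begin{thm}\label{th:gap}
\textbf{``Asymptotic gap''.} For every Reeb flow on $X$ and every
$\beta>\chi/2$, only finitely many resonances have $\Im\lambda\ge\beta$. If
$\Pi_\beta$ is their total spectral projector, then
$\|U_t(1-\Pi_\beta)\|_{\V\to\V}\le ce^{\beta t}$ for $t\ge0$.
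\end{thm}

The form $\alpha$ is \textbf{nondegenerate} if every closed orbit $\gamma$,
primitive or not, has a linearized Poincar\'e map with
$\det(1-\mathcal P_\gamma)\ne0$. Let $\ell_\gamma$ be the period and
$\ell^\sharp_\gamma$ the primitive period. We then put
\[
\Lambda_\alpha(t):=\sum_\gamma\varepsilon_\gamma\,\ell^\sharp_\gamma\,
\delta(t-\ell_\gamma),\qquad
\varepsilon_\gamma:=-\operatorname{sgn}\det(1-\mathcal P_\gamma).
\]

\begin{thm}\label{th:zeta}
\textbf{``Zeta function''.} Let $\Lambda=\Lambda_\alpha$ with $\alpha$
nondegenerate. More generally, let $\alpha$ be arbitrary and suppose that
$\Lambda=\lim\Lambda_{f_n\alpha}$ in $\mathcal D'(0,\infty)$, where the forms
$f_n\alpha$ are nondegenerate and $f_n\to1$ in $C^\infty$. Then
$e^{-\beta_0t}\Lambda$ is tempered for some $\beta_0$, and
\[
\zeta(\lambda):=\exp\Big(-\int_0^\infty\frac{e^{i\lambda t}}{t}\,\Lambda(t)\,dt\Big),
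\qquad\Im\lambda>\beta_0,
\]
extends holomorphically to $\Im\lambda>0$. Its zeros there are the resonances
of $\alpha$, with their multiplicities. For $\beta>\chi/2$, the function
$\zeta'/\zeta$ is polynomially bounded in $\Im\lambda\ge\beta$ when
$|\Re\lambda|$ is large.
\end{thm}

\begin{cor}\label{cor:npc}
\textbf{``Nonpositive curvature''.} Consider a closed oriented surface of
genus at least two with a smooth metric of curvature $K\le0$. Let $\gamma$ run
over the primitive conjugacy classes of its fundamental group, and let
$\ell(\gamma)$ be the length of the closed geodesics in the class. Then
\[
\prod_\gamma\big(1-e^{-s\ell(\gamma)}\big)
\]
extends holomorphically to $\Re s>0$. Let $h$ be the topological entropy of
the geodesic flow. If $h>\chi/2$, there is $\varepsilon>0$ such that
\begin{equation}\label{eq:pgt}
\sharp\{\gamma:\ \ell(\gamma)\le T\}=\mathrm{Li}(e^{hT})+O\big(e^{(h-\varepsilon)T}\big).
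\end{equation}
This holds in particular if $\min K>4\overline K$, where $\overline K$ is the
average of $K$.
\end{cor}

\paragraph{Remarks:}
\begin{itemize}
\item For a hyperbolic surface, Selberg's theorem and Theorem \ref{th:zeta}
show that, with finitely many exceptions, the resonances are
$\frac i2\pm\sqrt{E_j-1/4}$, where the $E_j$ are the Laplace eigenvalues. Then
\eqref{eq:weyl} is the classical Weyl law. The threshold $\chi/2$ in Theorem
\ref{th:gap} is attained in this case. That theorem is an analogue of
Tsujii's bound for contact Anosov flows \cite{Ts}.
\item If the flow preserves the metric, then $A=0$ and all resonances are
real. They are the frequencies of the CR-holomorphic one-forms and their
conjugates, that is, the levels of geometric quantization. So Theorem
\ref{th:weyl} counts quantum levels and Ruelle resonances by the same law.
\item The half plane in Theorem \ref{th:disc} cannot be enlarged. For a flat
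torus, $R_0(\lambda)$ has branch points on the real axis, and
$(H-\lambda)^{-1}d_0=d_0R_0(\lambda)$.
\item Corollary \ref{cor:anosov} alone should also be within reach of the
methods of \cite{FT2,FT3}. The other statements concern flows to which those
methods do not apply.
\item The condition $\min K>4\overline K$ holds for a hyperbolic surface in
which a thin flat cylinder has been inserted and smoothed. For such surfaces
the leading term of \eqref{eq:pgt} is known \cite{CKW}. The error term is due
to Pollicott and Sharp \cite{PS} in negative curvature.
\end{itemize}

\subsection{Proof of Theorem \ref{th:disc} about the discrete spectrum}

We first show that $P$ is a bounded perturbation of a self-adjoint operator
whose part in $\V_-$ has compact resolvent. Fredholm theory then applies.
Denote by $0<\mu_1\le\mu_2\le\dots$ the eigenvalues of $|C|$ on $\E_-$.

\begin{lem}\label{lem:block}
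On $\V_-\oplus\V_+$ we have
\begin{equation}\label{eq:block}
P=\begin{pmatrix}T_-&-B^*\\ B&T_+\end{pmatrix},
\end{equation}
with $T_\pm$ self-adjoint and $B$ bounded. The operator $T_-$ has compact
resolvent, its spectrum is symmetric about $0$, and the $j$-th eigenvalue of
$|T_-|$ is $\mu_j+O(1)$.
\end{lem}

\begin{proof}
For smooth $u,v\in\V$, \eqref{eq:P} gives $(Pu|v)_\V=-(\sigma Cu\,|\,|C|v)$.
So the diagonal blocks are symmetric, and the off-diagonal blocks are minus
the adjoints of each other. They are bounded by Lemma \ref{lem:basic}. After
subtracting them we are left with a symmetric operator which still generates
a group. It is therefore self-adjoint.

Let $u\in\V_-$ be smooth and $w:=|C|u$, so that $T_-u=\Pi_-\sigma w$. We
compute $(L\sigma w|\sigma w)$ in two ways. By \eqref{eq:L} it equals
$-\|w\|_\V^2+O(\|w\|^2)$, and $\|w\|^2\le\|w\|_\V\|u\|_\V$. It also equals
\[
-\|T_-u\|_\V^2+\big\||L|^{1/2}(1-\Pi_-)\sigma|L|u\big\|^2
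=-\|T_-u\|_\V^2+O(\|u\|_\V^2),
\]
by Lemma \ref{lem:basic}. Hence
$\big|\|T_-u\|_\V-\||C|u\|_\V\big|\le c\|u\|_\V$. The min-max principle gives
the compactness of the resolvent and the comparison of eigenvalues. Complex
conjugation commutes with $C$ and anticommutes with $\sigma$, which gives the
symmetry.
\end{proof}

For $\Im\lambda\neq0$, multiply $P-\lambda$ on the left by the inverse of
$(T_-\oplus T_+)-\lambda$. We obtain
\[
\begin{pmatrix}1&-(T_--\lambda)^{-1}B^*\\ (T_+-\lambda)^{-1}B&1\end{pmatrix}.
\]
This is an invertible triangular operator plus a compact one, and it is
invertible for $|\Im\lambda|>\|B\|$. The analytic Fredholm theorem gives the
first assertion.

We have $H=-iD+id_0d_1$ and $D=D\Pi$. So for $\Im\lambda\gg1$,
\[
\lambda(H-\lambda)^{-1}=-1-iD\,R(\lambda)\,\Pi+i\,d_0R_0(\lambda)d_1 .
\]
The right hand side is meromorphic in $\Im\lambda>0$. At a pole $\lambda_0$,
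the residue of $\lambda^{-1}R(\lambda)$ is $-P^{-1}$ times the spectral
projector. Since $D$ is injective on $\V$ and $\Pi\Omega$ is dense, the
residue of $(H-\lambda)^{-1}$ has the same rank. \qed

\subsection{Proof of Theorem \ref{th:weyl} about the Weyl law}

\paragraph{Steps of the proof:}
We count the $\mu_j$, first globally and then in unit intervals. We then
identify the resonances with the spectrum of a bounded perturbation of $T_-$.

\begin{lem}\label{lem:global}
$N_-(E):=\sharp\{j:\mu_j\le E\}=\dfrac{\Vol}{4\pi^2}E^2+o(E^2)$.
\end{lem}

\begin{proof}
Let $\frac34\le a<1$, and let $N_a$ be the counting function of $L_a$. By
Proposition \ref{pr:hypo},
\begin{equation}\label{eq:Na}
\lim_{E\to\infty}E^{-2}N_a\big((1-a)E\big)=\frac{\Vol}{4\pi^2}\big(1+O((1-a)^2)\big).
\end{equation}
Since $L_a$ is affine in $a$, we have $L_a=(2-a)L_1-(1-a)L$ and
$L_1=\frac12(L_0+L)$. On $\E_-$, Lemma \ref{lem:basic} gives
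$(L_1u|u)=\|d_1u\|^2\le c\|u\|^2$. So $L_a\le(1-a)|L|+c$ on this subspace, and
\[
N_-(E)\le N_a\big((1-a)E+c\big).
\]
For the converse write $u=u_-+u'$ with $u_-=\Pi_-u$. Since $L_1\ge0$, we have
$(L_1u|u)\ge\frac12(L_1u'|u')-c\|u\|^2$. Since $(Lu'|u')\ge0$ and
$1-a\le\frac14$, it follows that
\[
(L_au|u)\ge(1-a)(|L|u_-|u_-)+\tfrac14(L_0u'|u')-c\|u\|^2 .
\]
By the min-max principle,
\[
N_a\big((1-a)E-c\big)\le N_-(E)+N_0\big(4(1-a)E\big).
\]
The last term is $O((1-a)^2E^2)$ for large $E$. We use \eqref{eq:Na}, let
$E\to\infty$, and then let $a\to1$.
\end{proof}

\begin{lem}\label{lem:local}
$\sharp\{j:|\mu_j-E|\le1\}\le cE$ for $E\ge1$.
\end{lem}

\begin{proof}
Let $u$ be in the span of the corresponding eigenvectors. Then
$\|(L+E)u\|\le\|u\|$, so $\|(L+E)\sigma u\|\le c\|u\|$ by \eqref{eq:L}. Since
$L\ge0$ on $\E_0$,
\[
\|d_1^*d_1u\|=\|d_0d_0^*\sigma u\|=\|L\Pi_0\sigma u\|\le c\|u\| .
\]
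Now $\st\LV=d_1^*d_1-C$, so
\begin{equation}\label{eq:freq}
\|(\st\LV-E)u\|\le c\|u\|,\qquad\|u\|_{S^1}^2\le cE\|u\|^2 .
\end{equation}
Cover $X$ by finitely many Darboux charts, in which
\begin{equation}\label{eq:darboux}
\alpha=dt+x\,dy,\qquad V=\partial_t,\qquad
\xi=\operatorname{span}(Z_1,Z_2),\quad Z_1=\partial_x,\quad Z_2=\partial_y-x\partial_t .
\end{equation}
In each chart, let $f$ be a component of $u$ in a frame which diagonalizes
$\st$. By \eqref{eq:freq}, $\|(\partial_t-i\omega)f\|\le c\|u\|$, where
$\omega=E$ for one component and $\omega=-E$ for the other.

Cut the charts into $O(\delta^{-3}E)$ boxes with sides $\delta E^{-1/2}$ in
$x,y$ and $\delta$ in $t$. On a box centered at $x=x_0$ put
$g:=e^{-i\omega(t+x_0y)}f$. Then
\[
|\partial_yg|\le|Z_2f|+c|(\partial_t-i\omega)f|+\delta E^{1/2}|f| .
\]
If $g$ has mean zero on the box, Poincar\'e's inequality bounds $\int|f|^2$
over the box by
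\[
c\delta^2\int\Big(E^{-1}|Z_1f|^2+E^{-1}|Z_2f|^2+|(\partial_t-i\omega)f|^2+|f|^2\Big).
\]
If all these means vanish, we get $\|u\|^2\le c\delta^2\|u\|^2$. For a small
fixed $\delta$ this forces $u=0$. So the dimension is at most the number of
means, which is $O(E)$.
\end{proof}

By Lemmas \ref{lem:block}, \ref{lem:global} and \ref{lem:local}, the
eigenvalues of $T_-$ satisfy both estimates in \eqref{eq:weyl}. By Proposition
\ref{pr:MM}, so do the eigenvalues of any bounded perturbation of $T_-$. By
Proposition \ref{pr:krein}, there is such a perturbation whose eigenvalues,
once reflected into $\Im\lambda\ge0$, are exactly the resonances with their
multiplicities. This proves the theorem. \qed

\subsection{Proof of Corollary \ref{cor:anosov} about Anosov flows}

A contact Anosov flow is mixing \cite{Li}. In dimension three the splitting
$\xi=E_s\oplus E_u$ is of class $C^1$ \cite{HK}.

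Suppose that $Pv=\lambda v$ with $\lambda$ real. Then $u:=Dv\in S^{-1}$
satisfies $M_tu=e^{-i\lambda t}u$, and $\Pi u=i\lambda v$ by \eqref{eq:P}. By
\eqref{eq:Pi0} we can write $u=w+d_0\psi$, with $w\in L^2$ and
$\psi=\Delta^{-1}d_0^*u\in L^2$. If $Z$ is a $C^1$ section of $E_s$, then
\[
e^{-i\lambda t}\int u(Z)\,dx=\int(\phi_{-t}^*w)(Z)\,dx
-\int(\psi\circ\phi_{-t})\operatorname{div}Z\,dx .
\]
As $t\to-\infty$, the first term tends to $0$ by contraction and the second by
mixing. So $\int u(Z)\,dx=0$. The same holds for sections of $E_u$, using
$t\to+\infty$. Hence $u=0$ and $v=0$. The non-real resonances are the usual
ones, since both are the poles of the same resolvent. \qed

\subsection{Proof of Theorem \ref{th:gap} about the asymptotic gap}

\begin{lem}\label{lem:model}
Let $Z_1,Z_2$ be as in \eqref{eq:darboux} and $f,g\in C_0^\infty(\mathbb R^3)$.
With $c$ independent of $\rho>0$,
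\[
|(\partial_tf|g)|\le c\rho^{-1/2}
\big(\rho^{-1}\|Z_1f\|+\rho\|Z_2f\|\big)\big(\|Z_1g\|+\|Z_2g\|\big).
\]
\end{lem}

\begin{proof}
Take the Fourier transform in $(y,t)$, with dual variables $(\eta,\omega)$,
and put $r=|\omega|^{1/2}(x-\eta/\omega)$. Then $Z_1=|\omega|^{1/2}\partial_r$
and $|Z_2|=|\omega|^{1/2}|r|$. It remains to use, for functions of $r$,
\[
\|g\|_{L^\infty}\le c\big(\|g'\|+\|rg\|\big),\qquad
\|f\|_{L^1}\le c\rho^{-1/2}\big(\rho^{-1}\|f'\|+\rho\|rf\|\big).
\]
The second inequality follows from the case $\rho=1$ by dilation.
\end{proof}

Fix $t\ge0$. We claim that, with $c$ independent of $t$,
\begin{equation}\label{eq:ess}
|[M_tu,v]|\le c\rho_t^{1/2}\big(\|u\|_{S^1}+c_t\|u\|\big)\big(\|v\|_{S^1}+c_t\|v\|\big).
\end{equation}
For the first term in \eqref{eq:hel} this is clear, because
$\|d_1M_tu\|=\|d_1u\|$.

For the second term, use a partition $\sum\theta_i^2=1$ subordinate to Darboux
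charts. Since $\sum\theta_iV\theta_i=0$, the term is the sum of the same
expressions for $u':=\theta_iM_tu$ and $v':=\theta_iv$. We choose each chart so
that, at its center, $(Z_1,Z_2)$ is orthonormal for our metric and
$(\rho^{-1}Z_1,\rho Z_2)$ is orthonormal for the metric transported by
$\phi_t$. Here $1\le\rho\le\rho_t$. We take the charts so small that this
stays true throughout, up to a factor $2$.

With $u'_j=u'(Z_j)$ and $v'_j=v'(Z_j)$, the expression to bound is
$(\partial_tu_1'|v_2')-(\partial_tu_2'|v_1')$. For the transported metric,
$|u'|^2$ is comparable to $\rho^{-2}|u_1'|^2+\rho^2|u_2'|^2$. So
$\rho^{-1}\|Z_1u_j'\|+\rho\|Z_2u_j'\|$ is at most $c\rho$ times the local $S^1$
norm of $u$, plus terms without derivatives. Lemma \ref{lem:model} and a
summation over $i$ give \eqref{eq:ess}.

Since $S^1\subset L^2$ is compact, \eqref{eq:ess} shows that the essential
norm of $U_t$ on $\V$ is at most $c\rho_t^{1/2}$. So the essential growth
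bound of $U_t$ is at most $\chi/2$. The theorem is then the standard
decomposition of a quasi-compact semigroup \cite[Theorem V.3.1]{EN}. \qed

\medskip
In particular $R(\lambda)$ is bounded for $\Im\lambda\ge\beta>\chi/2$ and
$|\Re\lambda|$ large.

\subsection{Proof of Theorem \ref{th:zeta} about the zeta function}

\paragraph{Steps of the proof:}
We write $\Lambda_\alpha$ as the difference of the flat traces of $U_t$ and
$M_t^0$. We then intertwine these two groups up to small errors. Terms which
are quadratic in the errors are trace class. The single linear term is
estimated directly.

\subsubsection{A class of operators}

Let $\mathfrak A$ be the class of operators generated by bundle maps,
derivatives along $\xi$, smoothing operators, and the inverses
$\Delta^{-1},L^{-1}$ (set to zero on the kernels). We give order $1$ to the
derivatives and order $-2$ to the inverses. An operator of order $m$ maps
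$S^k$ to $S^{k-m}$, and its commutator with $\LV$ again has order $m$. The
class contains $\Pi$ and $C^{-1}:=\Pi L^{-1}$.

We use these operators between the two spaces $L^2(X)$ and $\V$. Orders are
then measured in the scales $S^k$ and $\Pi S^{k+1}$. Let $\mathsf P$ stand for
$H_0$ or $P$, and $\mathsf R$ for $R_0$ or $R$, according to the space. Put
$\delta Q:=\mathsf PQ-Q\mathsf P$. Since $(P-H)\Pi=[H,\Pi_0]\Pi$ has order
$0$, the map $\delta$ preserves orders. Define
\[
\mathcal O:=\{\mathsf P\kappa_1+\kappa_2:\ \kappa_1,\kappa_2\text{ of order }-2\}.
\]
This set is stable under $\delta$, and under multiplication on either side by
operators of order $0$.

\begin{lem}\label{lem:trace}
Consider a product of two elements of $\mathcal O$ and of powers of
$\mathsf R(\lambda)$, in which one power has exponent at least $4$. It is
trace class, and meromorphic in $\Im\lambda>0$. Its trace norm is bounded by a
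polynomial in $|\lambda|$, $\|R(\lambda)\|$ and $\|R_0(\lambda)\|$.
\end{lem}

\begin{proof}
Let $\kappa$ have order $-2$, and fix $\lambda_1$ with $\Im\lambda_1$ large.
For $g\in L^2$, both $f=R_0(\lambda_1)\kappa g$ and $Vf$ are in $S^2$. So $f$
is in the usual Sobolev space $H^2$, whose embedding in $L^2$ is
Hilbert--Schmidt in dimension three. In the same way, for $g\in\V$, both
$u=R(\lambda_1)\kappa g$ and $\LV u$ are in $S^3$. So $u$ and its derivatives
along $\xi$ are in $H^2$.

Thus $\mathsf R(\lambda_1)\kappa$ is Hilbert--Schmidt. By the resolvent
identity so is $\mathsf R(\lambda)\kappa$. Taking adjoints, for
$[\cdot,\cdot]$ in the case of $\V$, and reversing time, we get the same for
$\kappa\mathsf R(\lambda)$. Hence $\mathsf R^2O$ and $O\mathsf R^2$ are
Hilbert--Schmidt for $O\in\mathcal O$.

Finally $O\mathsf R-\mathsf RO=\mathsf R\,\delta O\,\mathsf R$. Using this
twice if necessary, we move two of the four resolvents across one factor from
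$\mathcal O$. Each resulting term has two Hilbert--Schmidt factors.
\end{proof}

\subsubsection{An approximate intertwining}

Define two operators of order $0$,
\[
J:=d_1:\V\to L^2(X),\qquad I:=\Pi d_1^*\Delta^{-1}:L^2(X)\to\V .
\]
Modulo smoothing operators we have
\begin{equation}\label{eq:IJ}
1-JI=(H_0\Delta^{-1})^2,\qquad 1-IJ=(PC^{-1})^2,\qquad
\delta J=-H_0\Delta^{-1}d_1A .
\end{equation}
The first identity follows from \eqref{eq:Pi0} and \eqref{eq:dd}. For the
second, use $d_1^*\Delta^{-1}d_1=\sigma d_0\Delta^{-1}d_0^*\sigma$ and
$\Pi\sigma\Pi=-PC^{-1}$. For the third, use $Pu=Hu-\Pi_0Hu$ and the identity
$d_0^*\LV u=d_1Au$, which holds when $d_0^*u=0$.

In particular $\delta J\in\mathcal O$. Also
$J\,\delta I=\delta(JI)-\delta J\,I\in\mathcal O$, and therefore
$\delta I=IJ\,\delta I+(1-IJ)\delta I\in\mathcal O$. Two resolvent identities
give
\begin{equation}\label{eq:second}
JRI-R_0JI=R_0\,\delta J\,I\,R_0-R_0\,\delta J\,R\,\delta I\,R_0 .
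\end{equation}
By Lemma \ref{lem:trace} we can define, with $N=7$,
\[
\Theta(\lambda):=\tr\partial_\lambda^N\big((1-IJ)R\big)
-\tr\partial_\lambda^N\big(R_0(1-JI)\big)
-\tr\partial_\lambda^N\big(R_0\,\delta J\,R\,\delta I\,R_0\big).
\]
This function is meromorphic in $\Im\lambda>0$. By \eqref{eq:second}, the
operator $-R_0\,\delta J\,R\,\delta I\,R_0$ has the same polar parts as $JRI$.
Polar parts have finite rank, so their traces are cyclic. Hence at a resonance
$\lambda_0$ the polar part of $\Theta$ is
\begin{equation}\label{eq:polar}
\partial_\lambda^N\tr(\text{polar part of }R)
=\partial_\lambda^N\frac{m(\lambda_0)}{\lambda_0-\lambda}.
\end{equation}

\subsubsection{The trace formula}

Let $\alpha$ be nondegenerate and $\varphi\in C_0^\infty(0,\infty)$. Put
$M_\varphi:=\int\varphi(t)M_t\,dt$, and define $M^0_\varphi$ and $U_\varphi$
likewise. Let $\Sigma\subset T^*X\setminus0$ be the annihilator of $V$. The
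wave front relation of $M_\varphi$ lies in $\Sigma\times\Sigma$ and does not
meet the diagonal.

We recall that an operator $Q$ whose wave front relation avoids the diagonal
has a flat trace, $\trf Q=\lim\tr(E_\epsilon Q)$, where the $E_\epsilon$ are
mollifiers \cite{DZ}. It vanishes on commutators with pseudodifferential
operators, and it is the usual trace when $Q$ is trace class.

The operators $\Delta$ and $L$ are elliptic near $\Sigma$. So an element of
$\mathfrak A$ is the sum of a classical pseudodifferential operator and a
remainder which becomes smoothing when composed, on either side, with a
microlocal cutoff near $\Sigma$. The rules above therefore apply to products
of $M_\varphi$ with elements of $\mathfrak A$.

Since $\tr\mathcal P_\gamma-2=-\det(1-\mathcal P_\gamma)$, Guillemin's trace
formula \cite{Gu,DZ} gives
\[
\Lambda_\alpha(\varphi)=\trf M_\varphi-2\trf M_\varphi^0 .
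\]
Let $b_1$ be the first Betti number of $X$. By \eqref{eq:Pi0} and
$M_td_0=d_0M_t^0$,
\[
\trf(\Pi_0M_\varphi)=\trf M^0_\varphi+(b_1-1)\textstyle\int\varphi .
\]
Also $\Pi M_\varphi=U_\varphi\Pi$. Consequently
\begin{equation}\label{eq:tf}
\Lambda_\alpha(\varphi)=\tr\big((1-IJ)U_\varphi\big)-\tr\big(M_\varphi^0(1-JI)\big)
+\trf\big(JU_\varphi I-M_\varphi^0JI\big)+(b_1-1)\textstyle\int\varphi .
\end{equation}
We insert \eqref{eq:second} in the third term, using
$\int_0^\infty e^{i\lambda t}U_t\,dt=-iR(\lambda)$. The first term on the right
of \eqref{eq:second} contributes
\[
\tau(\varphi):=i\trf\int t\varphi(t)\int_0^1M^0_{rt}\,\delta J\,I\,M^0_{(1-r)t}\,dr\,dt
=i\trf\big(\delta J\,I\,M^0_{t\varphi}\big).
\]
The last equality holds because the derivative in $r$ of the integrand is a
commutator with $H_0$.

\begin{lem}\label{lem:tau}
For some $c$ and $p$ we have
$|\tau(\varphi)|\le c\sum_{j\le p}\int(1+t)|\varphi^{(j)}(t)|\,dt$.
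\end{lem}

\begin{proof}
By \eqref{eq:IJ}, $\delta J\,I=-H_0k$ modulo a smoothing operator, with
$k:=\Delta^{-1}d_1AI$. The factor $H_0$ becomes a derivative of the test
function. So it suffices to bound $\trf(kM^0_\psi)$ by a $C^p$ norm of $\psi$,
uniformly for $\psi$ supported in a short interval around any time $t_0$.

Write $k=k_0+k'$, with $k_0$ classical of order $-2$ and $k'$ negligible near
$\Sigma$. Since $H_0$ is elliptic away from $\Sigma$, we have
$k'=k''H_0^4$ modulo a smoothing operator, with $k''$ trace class. As $M_t^0$
is unitary, $k'$ gives the required bound.

Next, $k_0M^0_\psi=k_0M^0_{\psi_0}M^0_{t_0}$ with $\psi_0=\psi(\cdot+t_0)$. In
flow box coordinates, let $\omega$ be dual to time and $\eta\in\mathbb R^2$
dual to the other variables. Then $M^0_{\psi_0}$ is the Fourier multiplier
$\hat\psi_0(\omega)$. For $|\eta|\ge1$ the symbol of $k_0$ is
\[
|\eta|^{-4}\langle A\st\eta,\st\eta\rangle+O\big((1+|\omega|)|\eta|^{-3}\big).
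\]
The remainder is integrable against $\hat\psi_0$. The main term is homogeneous
of degree $-2$, and has mean zero on circles because $\tr A=0$. Its
restriction to $|\eta|\ge1$ is a truncated Calder\'on--Zygmund kernel, so it
has a bounded Fourier transform. Thus $k_0M^0_{\psi_0}$ has a bounded kernel.
Composition with $M^0_{t_0}$ does not change the supremum of the kernel, and
$\Vol$ times this supremum bounds the flat trace.
\end{proof}

\subsubsection{End of the proof}

By Lemma \ref{lem:tau}, $\tau$ extends to a tempered distribution supported in
$[0,\infty)$. Its Laplace transform is holomorphic in $\Im\lambda>0$, and
polynomially bounded in $\Im\lambda\ge\beta$ for every $\beta>0$.

Apply \eqref{eq:tf} to $t^N\varphi$. Write the remaining operators as
integrals of resolvents over a line $\Im\lambda=\beta_0\gg1$, and integrate by
parts $N$ times. The integrands are then trace class, and their traces add up
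to $\Theta$. This identifies $t^N\Lambda_\alpha$ on $(0,\infty)$ with an
inverse Laplace transform. Since $\Lambda_\alpha$ vanishes near $0$, and a
distribution supported at $0$ contributes a polynomial, we obtain
\begin{equation}\label{eq:final}
\partial_\lambda^N(\zeta'/\zeta)=-\Theta+G .
\end{equation}
Here $G$ is holomorphic in $\Im\lambda>0$, and polynomially bounded in
$\Im\lambda\ge\beta$ for every $\beta>0$. By \eqref{eq:polar}, $\zeta'/\zeta$
continues with simple poles of residue $m(\lambda_0)$ at the resonances. So
$\zeta$ continues holomorphically, with the stated zeros. The polynomial bound
follows from Theorem \ref{th:gap} and Lemma \ref{lem:trace}, by integrating
\eqref{eq:final} along vertical segments.

It remains to pass to the limit $f_n\alpha\to\alpha$. We rescale the metric on
$\xi$ by $f_n$. The spaces $S^k$ do not change, the coefficients of all our
differential operators converge in $C^\infty$, and the kernels of $\Delta$ and
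$L$ keep the dimensions $1$ and $b_1$. So the elements of $\mathfrak A$ used
above converge in norm on the scale $S^k$.

On the line $\Im\lambda=\beta_0$ the resolvents are uniformly bounded on the
finitely many spaces $S^k$ involved. They converge in norm from $S^{k+2}$ to
$S^k$. The operators $\mathsf R\kappa$ in the proof of Lemma \ref{lem:trace}
therefore converge in norm, and they uniformly gain two ordinary derivatives.
By interpolation they converge in Hilbert--Schmidt norm, since a gain of $7/4$
suffices. Hence $\Theta_n\to\Theta$ on the line, with a uniform polynomial
bound. The bound in Lemma \ref{lem:tau} is uniform too. It follows that
$\tau_n$ converges to a distribution with the same bound, and that
\eqref{eq:final} holds for $\Lambda$. \qed

\subsection{Proof of Corollary \ref{cor:npc} about nonpositive curvature}

Write the metric as $e^{2w}g_0$ with $g_0$ hyperbolic. The curvature of
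$e^{2(1-\epsilon)w}g_0$ has the sign of $-\epsilon+(1-\epsilon)e^{2w}K$, which
is negative. On the cosphere bundle these metrics give Anosov contact forms
$f_\epsilon\alpha$, with $f_\epsilon\to1$. Each nontrivial conjugacy class
contains exactly one of their closed geodesics, and its sign $\varepsilon_\gamma$
is $+1$. The ratios of their lengths to $\ell(\gamma)$ tend to $1$ uniformly.
So Theorem \ref{th:zeta} applies with
\[
\Lambda=\sum_\gamma\sum_{m\ge1}\ell(\gamma)\,\delta\big(t-m\ell(\gamma)\big).
\]
With $s=-i\lambda$, the function $\zeta$ is the product in the statement. This
proves the continuation.

By \cite{CKW}, the left hand side of \eqref{eq:pgt} is asymptotic to
$e^{hT}/(hT)$. So the only zero of the product in $\Re s\ge h$ is a simple one
at $s=h$. If $h>\chi/2$, Theorem \ref{th:gap} shows that it is the only zero in
some half plane $\Re s\ge h-\varepsilon_0$. By Theorem \ref{th:zeta} the
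logarithmic derivative is polynomially bounded there, away from $s=h$. These
two facts imply \eqref{eq:pgt} by the classical contour argument \cite{PS}.

Finally, suppose $-k^2\le K\le0$. A Jacobi field satisfies
$(k^2y^2+y'^2)'\le2k(k^2y^2+y'^2)$, so $\chi\le k$. Katok's inequality
\cite{Ka} gives $h^2\ge-\overline K$. Hence $\min K>4\overline K$ implies
$h>\chi/2$. \qed

\appendix

\section{Some results in operator theory}

\subsection{Hypoelliptic sub-Laplacians}

References: \cite{FoSt,BG} and \cite[Chapters 3 and 5]{Po} for the first part,
\cite{MS} and \cite[Chapter 6]{Po} for the second.

\begin{prop}\label{pr:hypo}
Let $L_a$ be a symmetric operator of the form \eqref{eq:La}.
\begin{enumerate}
\item If $a$ is not an odd integer, then $L_a$ is self-adjoint with discrete
spectrum and smooth eigenvectors. We have
$\operatorname{Dom}|L_a|^{k/2}=S^k$ for $k\ge0$, and $\bigcap S^k=C^\infty$.
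The same holds for $\Delta$.
\item If $|a|<1$, then $L_a$ is bounded below, and its counting function
satisfies
\[
N_a(E)\sim\frac{\Vol}{4\pi^2}\,E^2\sum_{k\ge0}
\Big(\frac1{(2k+1-a)^2}+\frac1{(2k+1+a)^2}\Big).
\]
\end{enumerate}
\end{prop}

The constant is that of the Heisenberg group. There the spectrum at frequency
$\omega\in\mathbb R$ consists of the Landau levels $(2k+1\pm a)|\omega|$, each
with density $|\omega|\,d\omega/4\pi^2$ per unit volume.

\subsection{Bounded perturbations of a self-adjoint operator}

The following is the comparison theorem of A.~Markus and V.~Matsaev
\cite{MM}, in the case of a bounded perturbation.

\begin{prop}\label{pr:MM}
Let $T$ be self-adjoint with compact resolvent and let $B'$ be bounded. Let
$n_T(E)$ and $n(E)$ count the eigenvalues of $T$ and $T+B'$ with real part in
$(0,E]$, with algebraic multiplicity. Then for large $E$,
\[
|n(E)-n_T(E)|\le c\big(1+n_T(E+c)-n_T(E-c)\big).
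\]
\end{prop}

\subsection{Nonpositive invariant subspaces}

We include a proof of the next statement. Its first half is Krein's fixed
point argument \cite{Kr}.

\begin{prop}\label{pr:krein}
Let $P$ be as in Lemma \ref{lem:block}. There is a bounded operator $B'$ on
$\V_-$ with the following property. For $\Im\lambda\ge0$, $m(\lambda)$ is the
total algebraic multiplicity of $T_-+B'$ on the set $\{\lambda,\bar\lambda\}$.
\end{prop}

\begin{proof}
The projector $\Pi_-$ is injective on every nonpositive subspace. The maximal
nonpositive subspaces are the graphs of the contractions $G:\V_-\to\V_+$.
These contractions form a convex set, which is compact and metrizable for the
weak operator topology.

Take $\beta>\|B\|$. The operator $W:=(P-i\beta)(P+i\beta)^{-1}$ is invertible
and preserves $[\cdot,\cdot]$. So it sends the graph of $G$ to the graph of a
contraction $G'$. In terms of the blocks of $W$, $G'$ is determined by
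\[
G'(W_{--}+W_{-+}G)=W_{+-}+W_{++}G .
\]
The block $W_{-+}$ is compact, because $T_-$ has compact resolvent. Hence this
equation passes to weak limits, and $G\mapsto G'$ is continuous. By the
Schauder--Tychonoff theorem it has a fixed point $G$.

The graph $\mathcal N$ of $G$ is invariant under $(P+i\beta)^{-1}$. The
projector $\Pi_-$ identifies the part of $P$ in $\mathcal N$ with a restriction
of $T_--B^*G$. After adding $i\beta$, the former operator is onto and the
latter is injective. So the two coincide. We take $B':=-B^*G$.

Let $\mathcal N=\mathcal N_1\oplus\mathcal N'$ be the Riesz decomposition in
which the finite dimensional space $\mathcal N_1$ corresponds to
$\{\lambda,\bar\lambda\}$. We must show that $m(\lambda)=\dim\mathcal N_1$.

All powers of $P-\bar\lambda$ are surjective on $\mathcal N'$, so
$[\mathcal N',\mathcal R_\lambda]=0$. If $F\subset\mathcal R_\lambda$ is
nonpositive, then $F\oplus\mathcal N'$ is nonpositive, and $\Pi_-$ is injective
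on it. Since $\Pi_-\mathcal N'$ has codimension $\dim\mathcal N_1$ in $\V_-$,
we get $m(\lambda)\le\dim\mathcal N_1$.

Conversely, if $\lambda$ is real, then $\mathcal N_1$ is a nonpositive subspace
of $\mathcal R_\lambda$. If $\lambda$ is not real, the spectral projectors of
$P$ at $\lambda$ and $\bar\lambda$ are adjoint to each other for
$[\cdot,\cdot]$. So the form is nondegenerate on
$\mathcal R_\lambda\oplus\mathcal R_{\bar\lambda}$ and vanishes on each
summand. Its signature there is $(m(\lambda),m(\lambda))$, and $\mathcal N_1$ is
a nonpositive subspace of this sum. In both cases
$\dim\mathcal N_1\le m(\lambda)$.
\end{proof}

\end{document}
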